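\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ad}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\PPP}{\mathcal{P}}
\newcommand{\VVV}{\mathcal{V}}
\newcommand{\XXX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\GL}{\mathrm{GL}}
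\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\half}{\tfrac{1}{2}}

\title{Simultaneous non-vanishing of twisted L-values over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Given a cusp form on $\GL_2$ over a number field, its central L-value is known to become non-zero after twisting by a suitable character of finite order. This paper proves that a single character can be chosen for any finite set of cusp forms of even weight, over any number field, and in particular for any finite set of modular elliptic curves without complex multiplication. Furthermore, for all $d$ outside a set of density zero, there are infinitely many such characters of order exactly $d$. No assumption is made on the untwisted L-values, on ordinary primes, or on Galois representations.
\end{abstract}

\tableofcontents

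\section{Introduction}

Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_2$ over a number field $F$. Rohrlich proved that $L(\half, \pi \otimes \chi) \ne 0$ for infinitely many Hecke characters $\chi$ of finite order \cite{Roh89}, and Friedberg--Hoffstein showed that $\chi$ can be taken to be quadratic unless root numbers forbid it \cite{FH95}. Neither result gives a character that works for several representations at once, which is what is needed for a product of elliptic curves, or for the base change of one elliptic curve to an abelian extension. Moments of products of L-functions can treat two representations over $\QQ$ \cite{BM15, RY23}, but moments of arbitrarily long products are out of reach.

Over $\QQ$, algebraicity gets around this. A critical value vanishes for $\chi$ precisely when it vanishes for all Galois conjugates of $\chi$, and the average over these conjugates can be evaluated when the order of $\chi$ is nearly as large as its conductor \cite{Roh84, Chi02}. The same strategy applies to towers ramified at a single prime of degree one \cite{Xu26}, but such a tower is finite as soon as $F$ has a unit of infinite order. Over totally real fields, $p$-adic L-functions give another route \cite{DJR20}, but it needs a common ordinary prime and a non-central critical value, so it excludes elliptic curves. The following result settles the problem over every number field for representations of even weight, a class defined in Section \ref{sec:background} that contains Hilbert and Bianchi newforms of weight two.

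\begin{theorem}[Theorem \ref{thm:simultaneous}]
Let $F$ be a number field, and let $\pi_0, \pi_1, \dots, \pi_k$ be unitary cuspidal automorphic representations of $\GL_2$ over $F$ such that $\pi_1, \dots, \pi_k$ have even weight. Then there are infinitely many Hecke characters $\chi$ of finite order, unramified at any given finite set of places, such that
$$ L(\half, \pi_0 \otimes \chi)L(\half, \pi_1 \otimes \chi) \cdots L(\half, \pi_k \otimes \chi) \ne 0. $$
\end{theorem}

In particular, the case $k = 0$ is Rohrlich's theorem at the central point. Section \ref{sec:simultaneous} proves this result.

A finer problem, motivated by the conjectures of David--Fearnley--Kisilevsky \cite{DFK07}, is to fix the order $d$ of $\chi$. Fearnley--Kisilevsky--Kuwata used a congruence to treat an elliptic curve over $\QQ$ of analytic rank zero and a large prime $d$ \cite{FKK12}. Kriz--Nordentoft developed this into a theory of horizontal $p$-adic L-functions \cite{KN23}, and Fischer--Nordentoft obtained simultaneous non-vanishing for newforms over $\QQ$ whose untwisted central values are all non-zero \cite{FN26}. For one elliptic curve over $\QQ$ of arbitrary rank and without complex multiplication, Kriz--Nordentoft reached a set of $d$ of density one, using cases of Kurihara's conjecture that come from the Iwasawa main conjecture. Multiple Dirichlet series give further results when $F$ contains the $d$-th roots of unity \cite{BBCFH04}. The following result reaches density one over any number field and for any number of forms, of any analytic ranks.

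\begin{theorem}[Theorem \ref{thm:order}]
Let $F$ be a number field, and let $\pi_1, \dots, \pi_k$ be unitary cuspidal automorphic representations of $\GL_2$ over $F$ of even weight. Then there is a set of positive integers $d$ of natural density one for which
$$ \#\left\{\chi \ \text{of order} \ d \ \text{and conductor of norm at most} \ X \ \middle| \ \prod_{i = 1}^k L(\half, \pi_i \otimes \chi) \ne 0\right\} \gg \frac{X}{\log X} $$
as $X \to \infty$, where the implied constant depends on $d$ and on the $\pi_i$.
\end{theorem}

Note that this does not cover every $d$. The method says nothing about prime $d$, and in the cases treated by Kriz--Nordentoft and Fischer--Nordentoft their count is larger by a small power of $\log X$. Section \ref{sec:order} proves this result and gives a consequence for Mordell--Weil groups.

Both results rest on an estimate for averages over Galois orbits that are too short to be evaluated individually. The twisting character is written as $\chi\psi$, where $\psi$ is a Dirichlet character of comparatively small conductor. Section \ref{sec:average} shows that the average of $L(\half, \pi \otimes \chi\psi)$ over the conjugates of $\psi$ is close to $1$ in mean square over $\chi$, with a power saving in the conductor of $\psi$. Section \ref{sec:primes} constructs moduli for which this saving exceeds the number of characters lost to units. It follows that almost every $\chi$ in the resulting family works for a given $\pi$, so some $\chi$ works for all the $\pi_i$. Finally, a congruence between modular symbols turns this one character into infinitely many of order $d$.

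\section{Background and conventions}

\label{sec:background}

This section fixes notation and states the standard facts that will be needed.

Throughout, $F$ is a number field of degree $n$, with ring of integers $\OOO$, different $\fd$, ideal norm $\Nm$, and ad\`ele ring $\Ad$. The ray class group modulo an ideal $\fm$, with no condition at the infinite places, is denoted $\Cl_\fm$. A \textbf{character} will mean a character of some $\Cl_\fm$, viewed also as an id\`ele class character trivial on $F_\infty^\times$, and $\XXX(\fq)$ denotes the set of characters of conductor exactly $\fq$. A Dirichlet character of odd order gives a character by composition with the norm. Euler's function is denoted $\phi$.

A \textbf{representation} will mean a unitary cuspidal automorphic representation $\pi$ of $\GL_2(\Ad)$, with conductor $\fn$, central character $\omega$, and finite L-function $L(s, \pi) = \sum_\fa \lambda(\fa)\Nm\fa^{-s}$. Implied constants may depend on $F$, on the representations, and on an arbitrarily small $\epsilon > 0$. By Gelbart--Jacquet \cite{GJ78}, the adjoint lift of $\pi$ is automorphic, and the Satake parameters of $\pi$ at $\fp$ have absolute value at most $\Nm\fp^{1/4}$. Rankin--Selberg theory for the adjoint lift \cite{JS81} shows that $\sum_\fp |\lambda(\fp)|^4\Nm\fp^{-s}$ converges for $s > 1$. The bound on the Satake parameters controls the higher prime powers, so
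\begin{equation}
\label{eq:fourth}
\sum_{\Nm\fa \le x} |\lambda(\fa)|^4 \ll x^{1 + \epsilon}.
\end{equation}

A representation has \textbf{even weight} if at each infinite place $v$ it is the discrete series of some even weight $w_v \ge 2$ with trivial central character, when $v$ is real, or the base change of this to $\CC$, when $v$ is complex. There is no condition at the finite places. Such a representation is cohomological with respect to
$$ V = \bigotimes_{\sigma : F \to \CC} \mathrm{Sym}^{w_\sigma - 2} \otimes {\det}^{1 - w_\sigma / 2}, $$
which has a non-zero functional invariant under the diagonal torus. The algebraicity theorem of Shimura and Hida \cite[Theorem I]{Hid94}, in the form given by Raghuram \cite[Theorem 1.1]{Rag16}, then has the following consequence.

\begin{proposition}
\label{prop:galois}
Let $\pi$ be a representation of even weight. Then there is a number field $\QQ(\pi) \subseteq \CC$ such that, for any character $\chi$ and any $\sigma \in \mathrm{Aut}(\CC / \QQ(\pi))$, the value $L(\half, \pi \otimes \chi)$ vanishes if and only if $L(\half, \pi \otimes \chi^\sigma)$ does.
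\end{proposition}

Write
$$ a(y) = \begin{pmatrix} y & 0 \\ 0 & 1 \end{pmatrix}, \qquad u(x) = \begin{pmatrix} 1 & x \\ 0 & 1 \end{pmatrix}. $$
Let $\mathbf{e}$ be the standard character of $\Ad / F$, and let $d^\times y$ be a product Haar measure on $\Ad^\times$ giving each $\OOO_v^\times$ volume $1$. A cusp form $\varphi \in \pi$ with Whittaker function $W = \bigotimes_v W_v$ satisfies $\varphi(g) = \sum_{\alpha \in F^\times} W(a(\alpha)g)$ \cite{JL70}. At a finite place $v = \fp$, the vector $W_v$ will always be the one with
$$ W_v(a(y)) = \lambda(\fp^j)\Nm\fp^{-j / 2}, \qquad j = v(y) \ge 0, $$
and $W_v(a(y)) = 0$ for $v(y) < 0$. This is the newvector, up to a diagonal translation when $\fp \mid \fd$. The archimedean vector $W_\infty$ will be chosen as needed. For a squarefree ideal $\fm$, the ad\`ele $T_\fm$ has the inverse of a fixed uniformiser at each place dividing $\fm$, and $0$ elsewhere.

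The last ingredient is the large sieve inequality for a single modulus.

\begin{lemma}
\label{lem:sieve}
Let $\fq$ be an ideal, let $x \ge 1$, and let $c_\fa \in \CC$. Then
$$ \sum_{\chi \in \XXX(\fq)} \Bigl|\sum_{\Nm\fa \le x} c_\fa\chi(\fa)\Bigr|^2 \ll (\Nm\fq + x)\sum_{\Nm\fa \le x} |c_\fa|^2. $$
\end{lemma}

\begin{proof}
Let $\nu$ be the order of the image of $\OOO^\times$ in $(\OOO / \fq)^\times$, so that $\nu\#\Cl_\fq \ll \Nm\fq$. By orthogonality and Cauchy--Schwarz, it suffices to show that a ray class contains $O(\nu(1 + x / \Nm\fq))$ ideals $\fa$ of norm at most $x$. For some $\fc$ in a fixed set of integral representatives of the class group, each of these satisfies $\fa\fc = (\alpha)$, where all conjugates of $\alpha$ are $O(x^{1 / n})$. These $\alpha$ lie in at most $\nu$ residue classes modulo $\fq$. Distinct elements of one residue class differ by at least $\Nm\fq^{1 / n}$ in some embedding, so each residue class contributes $O(1 + x / \Nm\fq)$.
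\end{proof}

\section{Averages over Galois orbits}

\label{sec:average}

This section proves the main analytic estimate, which holds for every representation $\pi$.

A prime $r$ is \textbf{admissible} if it splits completely in $F$ and every integer $2 \le b \le r^{1 / 4}$ has multiplicative order greater than $r^{1 / 4}$ modulo $r$. In this section, $r$ is an admissible prime and $e$ is an odd divisor of $r - 1$ such that $r \le e^{9 / 8}$. Let $\Psi$ be the set of Dirichlet characters modulo $r$ of order $e$, with Gauss sums $\tau(\psi)$, and set
$$ J(b) = \frac{1}{\#\Psi}\sum_{\psi \in \Psi} \psi(b), \qquad K(b) = \frac{1}{\#\Psi}\sum_{\psi \in \Psi} \Bigl(\frac{\tau(\psi)}{\sqrt{r}}\Bigr)^{2n}\overline{\psi(b)}. $$

\begin{lemma}
\label{lem:sums}
For all $x \ge 1$ and all $b$,
$$ \sum_{2 \le \Nm\fa \le x} |\lambda(\fa)J(\Nm\fa)|^2 \ll x^{1 + \epsilon}r^{-1 / 16}, \qquad K(b) \ll r^{-3 / 8}. $$
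\end{lemma}

\begin{proof}
For $b$ coprime to $r$, the order $o$ of $\psi(b)$ does not depend on $\psi \in \Psi$, and $J(b) = \mu(o) / \phi(o)$. Each $o \mid e$ arises from $\phi(o)(r - 1) / e$ residues, and $(r - 1) / e \le r^{1 / 9}$, so
$$ \sum_{b \bmod r} |J(b)| \ll r^{1 / 8}. $$
If $2 \le b \le r^{1 / 4}$, then $o \ge r^{1 / 4 - 1 / 9}$ by admissibility, so $J(b) \ll r^{-1 / 8}$. Using the former bound for $x > r^{1 / 4}$ and the latter otherwise gives $\sum_{2 \le b \le x} |J(b)| \ll xr^{-1 / 8}$. Since $|J| \le 1$ and there are $O(b^\epsilon)$ ideals of norm $b$, the first statement follows from Cauchy--Schwarz and \eqref{eq:fourth}.

For the second statement, as in Luo--Rudnick--Sarnak \cite{LRS95}, write $\tau(\psi)^{2n} = \sum_c \psi(c)\mathrm{Kl}(c)$. Here $\mathrm{Kl}(c)$ is the sum of $\exp(2\pi i(x_1 + \dots + x_{2n}) / r)$ over $x_1 \cdots x_{2n} \equiv c \bmod r$. Deligne proved that $|\mathrm{Kl}(c)| \le 2nr^{n - 1 / 2}$ for $r \nmid c$ \cite{Del77}, so $K(b) \ll r^{-1 / 2}\sum_{c \bmod r} |J(c)| \ll r^{-3 / 8}$.
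\end{proof}

Now let $\fq$ be a squarefree ideal of norm $Q$, and assume that $\fq$, $r$, and $\fn\fd$ are pairwise coprime. For $\chi \in \XXX(\fq)$, the average of interest is
$$ \LLL(\pi, \chi) = \frac{1}{\#\Psi}\sum_{\psi \in \Psi} L(\half, \pi \otimes \chi\psi). $$
The archimedean Kirillov model contains $C_c^\infty(F_\infty^\times)$ \cite[Section 3]{JS81}. Fix a smooth vector $W_\infty$ such that $W_\infty(a(y))$ has integral $1$ and compact support contained in $1 \le |y| \le 2$, and let $\varphi \in \pi$ be the resulting cusp form. Let $h(x)dx / x$ be the pushforward of $W_\infty(a(y))d^\times y$ under $y \mapsto |y|$. Then $h$ is smooth and supported on $[1, 2]$, and $\int h(x)dx / x = 1$. For $M > 0$, set
$$ A_\chi(M) = \sum_\fa \frac{\lambda(\fa)\chi(\fa)J(\Nm\fa)}{\sqrt{\Nm\fa}}h\Bigl(\frac{\Nm\fa}{M}\Bigr). $$
Lemma \ref{lem:sieve} handles these sums for $M \le Q$, and also for $M \ge Qr^{2n}$ after applying the functional equation. In between, they will be written as periods over a translate of the diagonal torus, as in Venkatesh \cite{Ven10}, and bounded by the equidistribution of Hecke points, as in Clozel--Oh--Ullmo \cite{COU01}.

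\begin{lemma}
\label{lem:middle}
Let $Q \le M \le Qr^{2n}$. Then
$$ \sum_{\chi \in \XXX(\fq)} |A_\chi(M)|^2 \ll Q^{1 + \epsilon}\Bigl(\frac{1}{\#\Psi} + r^{13n}Q^{-1 / 4}\Bigr). $$
\end{lemma}

\begin{proof}
Let $Y$ be the quotient of $\GL_2(F) \backslash \GL_2(\Ad)$ by the diagonally embedded positive real scalars, with its invariant probability measure. For $\psi \in \Psi$, let $\psi_r$ be the product of its local components above $r$, and define
$$ \varphi_\psi(g) = \frac{\psi(\det g)}{\gamma_\psi}\sum_{b \in (\OOO / r)^\times} \psi_r(b)\varphi(gu(b / r)), \qquad \gamma_\psi = \sum_{b \in (\OOO / r)^\times} \psi_r(b)\mathbf{e}(b / r), $$
where $b / r$ is placed only at the places above $r$. At each $v \mid r$, the normalised sum over $b$ replaces the function $W_v(a(y))$ by the function equal to $\psi_v^{-1}$ on $\OOO_v^\times$ and to $0$ elsewhere. This does not increase its norm in $L^2(F_v^\times)$, which is the invariant norm on the Kirillov model, so $\|\varphi_\psi\|_2 \le \|\varphi\|_2$. Furthermore, the Whittaker function of $\varphi_\psi$ at $a(y)$ is $W(a(y))\psi(\Nm\fa)$, where $\fa$ is the ideal of $y$. The central characters $\omega\psi^2$ of the $\varphi_\psi$ are distinct because $e$ is odd, so the $\varphi_\psi$ are orthogonal. Thus if $\Phi$ is their average and $f = |\Phi|^2$, then
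\begin{equation}
\label{eq:mass}
\int_Y f \ll \frac{1}{\#\Psi}.
\end{equation}
Since $|\gamma_\psi| = r^{n / 2}$ and all derivatives of $\varphi$ are bounded, each fixed archimedean derivative of $f$ is $O(r^n)$. Note also that $f$ is right invariant under an open compact subgroup $U$ of $\GL_2(\widehat{\OOO})$ of index $O(r^{8n})$, which is the principal congruence subgroup of level $r^2$ above $r$ and is maximal outside $r\fn\fd$.

For $t > 0$, let $\CCC_t$ be the compact set of id\`ele classes of norm $t$, with the measure obtained by dividing $d^\times y$ by $dt / t$. Unfolding the Fourier expansion of $\Phi$ gives
$$ \int_{\CCC_{1 / M}} \Phi(a(y)u(T_\fq))\chi(y) = A_\chi(M)\prod_{v \mid \fq} \int_{\OOO_v^\times} \mathbf{e}_v(yT_{\fq, v})\chi_v(y)d^\times y, $$
where the terms with $v(y) > 0$ for some $v \mid \fq$ vanish because $\chi_v$ is ramified. The Gauss sum at $v = \fp$ has absolute value $\sqrt{\Nm\fp} / (\Nm\fp - 1)$, so Bessel's inequality yields
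\begin{equation}
\label{eq:bessel}
\sum_{\chi \in \XXX(\fq)} |A_\chi(M)|^2 \ll Q\int_{\CCC_{1 / M}} f(a(y)u(T_\fq)).
\end{equation}
Let $\varpi$ be the id\`ele with the fixed uniformisers at the places dividing $\fq$ and $1$ elsewhere, and let $H_\fq$ be the Hecke operator that averages over the $\prod_{\fp \mid \fq} (\Nm\fp + 1)$ right cosets in the double coset of $a(\varpi)$. Replacing $y$ by $yb$ for $b \in \prod_{v \mid \fq} \OOO_v^\times$ turns the integrand of \eqref{eq:bessel} into $f(a(y / \varpi)u(b)a(\varpi))$. The matrices $u(b)a(\varpi)$ represent $\prod_{\fp \mid \fq} (\Nm\fp - 1)$ of these right cosets. Averaging over $b$ and using $f \ge 0$ therefore gives
\begin{equation}
\label{eq:hecke}
\int_{\CCC_{1 / M}} f(a(y)u(T_\fq)) \ll Q^\epsilon\int_{\CCC_{Q / M}} (H_\fq f)(a(y)).
\end{equation}

Write $f = f_0 + f_1$, where $f_0(g)$ is the average of $f(xg)$ over $x \in \SL_2(F) \backslash \SL_2(\Ad)$. Then $f_0(g)$ only depends on the class of $\det g$ in $\Ad^\times / F^\times\RR_{> 0}$, and each $\CCC_t$ maps bijectively onto this group. The contribution of $f_0$ to the right hand integral of \eqref{eq:hecke} is hence a constant multiple of \eqref{eq:mass}.

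On the other hand, $f_1$ is orthogonal to all characters of the determinant. On the part of $L^2(Y)^U$ orthogonal to these, the continuous spectrum is tempered and the cuspidal spectrum satisfies the Gelbart--Jacquet bound, so $H_\fq$ has norm at most $\prod_{\fp \mid \fq} 2\Nm\fp^{-1 / 4} \ll Q^{-1 / 4 + \epsilon}$. Let $z \in F_\infty^\times$ have all components equal to $(Q / M)^{1 / n} \in [r^{-2}, 1]$, and set $f_2(g) = (H_\fq f_1)(ga(z))$. Conjugation by $a(z)$ has norm $O(r^2)$ on the Lie algebra of $\GL_2(F_\infty)$, and archimedean derivatives commute with $H_\fq$ and with $f \mapsto f_1$. Thus every monomial $D$ of degree at most $4n$ in a fixed basis of this Lie algebra satisfies
$$ \|Df_2\|_2 \ll r^{9n}Q^{-1 / 4 + \epsilon}. $$
Apply the Sobolev inequality on a fixed ball in $\GL_2(F_\infty)$, which has dimension $4n$, and integrate over $U$. For $g$ in a fixed compact subset of $\GL_2(\Ad)$, this gives
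$$ |f_2(g)| \ll \mathrm{vol}(U)^{-1 / 2}\sum_D \|Df_2\|_2 \ll r^{13n}Q^{-1 / 4 + \epsilon}. $$
Since $\CCC_{Q / M} = \CCC_1z$ and $\CCC_1$ is compact, the same bound holds for the contribution of $f_1$ to the right hand integral of \eqref{eq:hecke}. The result follows from \eqref{eq:bessel}.
\end{proof}

Combining the three ranges of $M$ gives the required estimate.

\begin{proposition}
\label{prop:variance}
Let $\pi$, $r$, $\Psi$, and $\fq$ be as above. Then
$$ \sum_{\chi \in \XXX(\fq)} |\LLL(\pi, \chi) - 1|^2 \ll (Qr)^\epsilon Q\bigl(r^{-1 / 16} + r^{13n}Q^{-1 / 4}\bigr). $$
\end{proposition}

\begin{proof}
Write $\|\cdot\|$ for the $\ell^2$-norm over $\chi \in \XXX(\fq)$. The term $\fa = \OOO$ of $A_\chi(M)$ is $h(1 / M)$, which vanishes for $M \ge 1$, and $A_\chi(M) = 0$ for $M < \half$. For $\half \le M \le Q$, Lemma \ref{lem:sieve} and Lemma \ref{lem:sums} give
\begin{equation}
\label{eq:short}
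\|A_\chi(M) - h(1 / M)\| \ll Q^{1 / 2 + \epsilon}r^{-1 / 32}.
\end{equation}

Now set $c = \Nm(\fn\fq^2\fd^2)$ and $C = cr^{2n}$. The functional equation reads
$$ L(\half + s, \pi \otimes \chi\psi) = w(\chi)\psi(c)\Bigl(\frac{\tau(\psi)}{\sqrt{r}}\Bigr)^{2n}C^{-s}\gamma(s)L(\half - s, \widetilde{\pi} \otimes \overline{\chi\psi}), $$
where $w(\chi)$ has absolute value $1$ and does not depend on $\psi$. Indeed, $\psi$ is an unramified twist at the finite places not above $r$, which accounts for $\psi(c)$. At each of the $n$ places above $r$, the representation $\pi \otimes \chi$ is unramified, so the local root number is $\tau(\psi)^2 / r$ up to a factor independent of $\psi$. The ratio of gamma factors $\gamma(s)$ only depends on $\pi_\infty$, and it is holomorphic of polynomial growth on vertical strips in $\Re(s) \le 0$.

Let $\widetilde{h}(s) = \int h(x)x^sdx / x$. Mellin inversion, a shift of contour to $\Re(s) = -2$, and an average over $\Psi$ yield
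$$ A_\chi(M) = w(\chi)\sum_\fa \frac{\overline{\lambda(\fa)\chi(\fa)}K(c^{-1}\Nm\fa)}{\sqrt{\Nm\fa}}h^*\Bigl(\frac{M\Nm\fa}{C}\Bigr), \qquad h^*(x) = \frac{1}{2\pi i}\int_{(-2)} \widetilde{h}(s)\gamma(s)x^sds, $$
where $c$ is inverted modulo $r$. The last contour can be moved to $\Re(s) = 0$, so $h^*(x) \ll (1 + x)^{-2}$. Suppose that $M \ge Qr^{2n}$, so that $C / M \ll Q$. Splitting the sum into dyadic ranges, Lemma \ref{lem:sieve}, Lemma \ref{lem:sums}, and \eqref{eq:fourth} give
\begin{equation}
\label{eq:long}
\|A_\chi(M)\| \ll r^{-3 / 8}\sum_{x = 1, 2, 4, \dots} \frac{(Q + x)^{1 / 2}x^\epsilon}{(1 + xM / C)^2} \ll \frac{Q^{1 / 2 + \epsilon}r^{-3 / 8}}{1 + M / C}.
\end{equation}

For large $\Re(s)$, the integral $\int_0^\infty A_\chi(M)M^{-s}dM / M$ is $\widetilde{h}(s)$ times the average of $L(\half + s, \pi \otimes \chi\psi)$. It converges for $\Re(s) > -1$ by \eqref{eq:long}, so setting $s = 0$ shows that
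$$ \LLL(\pi, \chi) - 1 = \int_{1 / 2}^\infty \bigl(A_\chi(M) - h(1 / M)\bigr)\frac{dM}{M}. $$
The result follows from Minkowski's inequality, using \eqref{eq:short}, Lemma \ref{lem:middle}, and \eqref{eq:long} in their respective ranges, and noting that $\#\Psi = \phi(e) \gg r^{1 / 16}$.
\end{proof}

\begin{remark}
Proposition \ref{prop:variance} is only useful when $\#\XXX(\fq)$ is larger than $Qr^{-1 / 16}$. When $\OOO^\times$ is infinite, the moduli $\fq$ have to be chosen so that its image in $(\OOO / \fq)^\times$ is small.
\end{remark}

\section{Divisors of shifted primes}

\label{sec:primes}

This section constructs the moduli and the orders to which Proposition \ref{prop:variance} will be applied. As in Rohrlich's work \cite{Roh89}, the units are controlled by using several primes $r$ for which the integers $r - 1$ have a large common divisor. The additional point needed here is that almost every integer is a multiple of such a divisor.

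For $m \ge 1$, an integer $e$ is \textbf{$m$-good} if there are at least $m$ admissible primes $r \le e^{1 + 1 / m}$ such that $r \equiv 1 \bmod e$.

\begin{lemma}
\label{lem:good}
Let $m \ge 1$. Then there is some $\eta_m > 0$ with the following property. If $G_m(x)$ is the set of $m$-good integers in $(x^{1 / 2}, x]$ whose prime factors all exceed $x^{\eta_m}$, then $\sum_{e \in G_m(x)} 1 / e \gg_m 1$ for all large $x$.
\end{lemma}

\begin{proof}
A prime $r \le x$ that splits completely in $F$ but is not admissible divides $b^j - 1$ for some $2 \le b \le x^{1 / 4}$ and $1 \le j \le x^{1 / 4}$, so there are $O(x^{3 / 4}\log x)$ such primes. By Chebotarev's density theorem, there are at least $3\kappa x / \log x$ admissible primes in $(x / 2, x]$, for some $\kappa > 0$ depending only on $F$.

Set $\delta = 1 / (2m + 2)$, and let $0 < \theta < \eta < \delta$. Write $r - 1 = k_re_r$, where $k_r$ is the part composed of primes at most $x^\eta$. The Brun--Titchmarsh inequality says that the number $P(l)$ of primes $r \le x$ with $r \equiv 1 \bmod l$ is at most $2x / (\phi(l)\log(x / l))$ for $l < x$ \cite[Theorem 2]{MV73}. Using this for $l \le x^{1 / 2}$, and $P(l) \le x / l$ otherwise,
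$$ \sum_{r \le x} \log k_r = \sum_{p \le x^\eta} \sum_{j \ge 1} P(p^j)\log p \le (4\eta + o(1))x. $$
Hence $\eta = \eta_m$ can be fixed so that at most $\kappa x / \log x$ primes $r \le x$ have $k_r > x^\delta$. If $k_r \le x^\theta$, then $r - 1$ has no prime factor in $(x^\theta, x^\eta]$. By Brun's upper bound sieve, the number of such primes $r \le x$ is $O(\theta x / (\eta\log x))$ for large $x$, with an absolute implied constant \cite[Theorem 2.2]{HR74}. Fix $\theta$ so that this is also at most $\kappa x / \log x$.

There remain at least $\kappa x / \log x$ admissible primes $r \in (x / 2, x]$, for which
$$ \tfrac{1}{3}x^{1 - \delta} \le e_r \le x^{1 - \theta}. $$
For large $x$, these satisfy $e_r > x^{1 / 2}$ and $r \le e_r^{1 + 1 / m}$, since $(1 - \delta)(1 + 1 / m) > 1$. The values of $e_r$ taken fewer than $m$ times account for at most $mx^{1 - \theta}$ primes, and all other values lie in $G_m(x)$. Each value $e$ has at most $1 / \eta$ prime factors, so it is taken at most $P(e) \ll_m x / (e\log x)$ times. Summing over $e$ gives the result.
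\end{proof}

For the rest of the paper, fix integers depending only on $F$ by
$$ B \ge \max\{1 / \eta_8, 32(n + 3)\}, \qquad m = n + 1 + 16B(13n + 1). $$

\begin{proposition}
\label{prop:density}
Let $y \ge 2$. Then the set $D(y)$ of positive integers $d$ with the following property has natural density one. There are an $m$-good divisor $e_1$ and an $8$-good divisor $e_2$ of $d$ such that
\begin{enumerate}
\item $e_1, e_2 > 1$ and all their prime factors exceed $y$,
\item $e_1$ divides $d / e_2$, which is coprime to $e_2$,
\item $e_1^{B / 2} \le e_2 \le e_1^{2B}$, and
\item $d$ has no prime factor in $(e_2, e_2^2]$.
\end{enumerate}
\end{proposition}

\begin{proof}
For large $x$, consider the disjoint intervals $I_1 = (x^{\eta_m}, x]$ and $I_2 = (x^{B\eta_8}, x^{2B}]$, and let $e_i$ be the largest divisor of $d$ composed of primes in $I_i$. If $e_1 \in G_m(x)$ and $e_2 \in G_8(x^B)$, then all four conditions hold. The integers $d$ for which this happens form a finite union of residue classes, of density
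$$ \Bigl(\sum_{e_1 \in G_m(x)} \frac{1}{e_1}\Bigr)\Bigl(\sum_{e_2 \in G_8(x^B)} \frac{1}{e_2}\Bigr)\prod_{p \in I_1 \cup I_2} \Bigl(1 - \frac{1}{p}\Bigr). $$
By Lemma \ref{lem:good} and Mertens's theorem, this is at least some $\beta > 0$ independent of $x$. For $j$ values of $x$ whose intervals are disjoint, these conditions are independent by the Chinese remainder theorem. Thus the complement of $D(y)$ has upper density at most $(1 - \beta)^j$ for every $j$.
\end{proof}

\section{Simultaneous non-vanishing}

\label{sec:simultaneous}

This section proves the first main result. Let $\pi_0, \pi_1, \dots, \pi_k$ be representations such that $\pi_1, \dots, \pi_k$ have even weight. Let $S$ be a finite set of primes of $F$, enlarged to contain those dividing $\fd$ or the conductor of some $\pi_i$.

Let $y$ be large in terms of these data, and let $d \in D(y)$, with divisors $e_1$ and $e_2$ as in Proposition \ref{prop:density}. Fix an admissible prime $r \le e_2^{9 / 8}$ such that $r \equiv 1 \bmod e_2$, and let $\Psi$ be the set of Dirichlet characters modulo $r$ of order $e_2$. Note that $r \nmid d$ by the fourth condition. Since $y$ is large, $\#\Psi > 2k$ and no prime in $S$ lies above $r$.

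For the same reason, the primes dividing $e_2$ are unramified in the compositum $E$ of $\QQ(\pi_1), \dots, \QQ(\pi_k)$. If $\chi$ has order coprime to $e_2$, then $\QQ(\zeta_{e_2})$ is linearly disjoint from $E(\chi)$, so the characters $\chi\psi$ for $\psi \in \Psi$ are conjugate over $E$. By Proposition \ref{prop:galois}, the condition
\begin{equation}
\label{eq:nonzero}
\prod_{i = 1}^k L(\half, \pi_i \otimes \chi\psi) \ne 0
\end{equation}
then holds for one $\psi \in \Psi$ if and only if it holds for all of them. A character $\chi$ will be called \textbf{suitable} if its order divides $d / e_2$, its conductor is squarefree and coprime to $r$ and $S$, and it satisfies \eqref{eq:nonzero}.

\begin{proposition}
\label{prop:suitable}
If $y$ is sufficiently large, then there is a suitable character $\chi$ such that $L(\half, \pi_0 \otimes \chi\psi) \ne 0$ for some $\psi \in \Psi$.
\end{proposition}

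\begin{proof}
The third condition of Proposition \ref{prop:density} gives
$$ e_1^{16(n + 3)} \le r \le e_1^{4B}. $$
Choose $m$ admissible primes that are at most $e_1^{1 + 1 / m}$ and congruent to $1$ modulo $e_1$, and let $\fq_0$ be the product of one prime of $F$ above each. These primes lie strictly between $y$ and $r$, so $\fq_0$ is coprime to $r$ and $S$, and $\Nm\fq_0 \le e_1^{m + 1}$.

The group $(\OOO / \fq_0)^\times$ surjects onto $(\mathbb{Z} / e_1\mathbb{Z})^m$, and $\OOO^\times$ is generated by at most $n$ elements. Hence $(\OOO / \fq_0)^\times / \OOO^\times$ has at least $e_1^{m - n}$ elements killed by $e_1$. It is a subgroup of $\Cl_{\fq_0}$, so $\Cl_{\fq_0}$ has at least $e_1^{m - n}$ characters of order dividing $e_1$. At least $2^{-m}e_1^{m - n}$ of them have the same conductor $\fq \mid \fq_0$. Since $\#\XXX(\fq) \ll \Nm\fq$ and $e_1 > y$ is large, its norm $Q$ satisfies
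$$ r^{4(13n + 1)} \le e_1^{m - n - 1} \le Q \le e_1^{m + 1}. $$
Choose $\epsilon$ in terms of $m$ and $B$ so that $(Qr)^\epsilon \le e_1$. For each $0 \le i \le k$, Proposition \ref{prop:variance} then gives
$$ \#\{\chi \in \XXX(\fq) \mid \LLL(\pi_i, \chi) = 0\} \ll e_1Qr^{-1 / 16} \le e_1^{m - n - 1}. $$
For large $y$, one of the $2^{-m}e_1^{m - n}$ characters therefore has $\LLL(\pi_i, \chi) \ne 0$ for all $i$. For each $i$, this means that $L(\half, \pi_i \otimes \chi\psi) \ne 0$ for some $\psi \in \Psi$. When $i \ge 1$, the same then holds for every $\psi \in \Psi$ by Proposition \ref{prop:galois}, so $\chi$ is suitable.
\end{proof}

\begin{theorem}
\label{thm:simultaneous}
Let $\pi_0, \pi_1, \dots, \pi_k$ be representations such that $\pi_1, \dots, \pi_k$ have even weight, and let $S$ be a finite set of primes of $F$. Then there are infinitely many characters $\chi$ unramified at $S$ such that $L(\half, \pi_i \otimes \chi) \ne 0$ for all $0 \le i \le k$.
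\end{theorem}

\begin{proof}
The set $D(y)$ is non-empty by Proposition \ref{prop:density}, so Proposition \ref{prop:suitable} gives such a character $\chi\psi$ for every large $y$. Its order is a multiple of $e_2 > y$, so infinitely many of these are distinct.
\end{proof}

\begin{remark}
Having even weight is preserved under twisting by any Hecke character of finite order. By twisting the $\pi_i$ first, the signs of $\chi$ and its ramification at $S$ can be made to agree with those of any given Hecke character of finite order.
\end{remark}

\section{Twists of fixed order}

\label{sec:order}

This section produces infinitely many suitable characters from one, using the integrality of modular symbols and the fact that a character of $p$-power order is trivial modulo the prime above $p$. For elliptic curves over $\QQ$, the resulting congruence was used by Fearnley--Kisilevsky--Kuwata \cite{FKK12}, and a form of it with explicit denominators is given by Angdinata \cite[Section 3]{Ang24}. The use of many auxiliary primes at once, which removes the need for the initial L-value to be a $p$-adic unit, is due to Kriz--Nordentoft \cite{KN23}. Here the auxiliary primes are found by varying $\psi \in \Psi$, so that no Galois representations are needed.

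Let $\pi$ be a representation of even weight, and let $\fm$ be a squarefree ideal coprime to $\fn\fd$. Viewing $x \in \Cl_\fm$ as an open subset of the id\`ele class group, define the \textbf{modular symbol}
$$ \mu_\fm(x) = \#(\OOO / \fm)^\times\int_x \varphi(a(y)u(T_\fm))d^\times y. $$
Fix a prime $p$ and an isomorphism $\CC \cong \overline{\QQ}_p$, which gives an absolute value $|\cdot|_p$ on $\CC$.

\begin{lemma}
\label{lem:bounded}
The vector $W_\infty$ can be chosen such that $Z = \int_{F_\infty^\times} W_\infty(a(y))d^\times y$ is non-zero, and such that $|\mu_\fm(x)|_p$ is bounded independently of $\fm$ and $x$.
\end{lemma}

\begin{proof}
This uses the usual cohomological description of the Mellin transform \cite{Hid94, Rag16}, which is as follows. Let $t$ be the number of infinite places of $F$, let $U$ be an open compact subgroup fixing the finite part of $W$, and let $\ell$ be a non-zero functional on $V$ invariant under the diagonal torus. The Eichler--Shimura--Harder map gives a closed and rapidly decreasing $t$-form $\Omega$ on the locally symmetric space of level $U$, with values in the sheaf $\VVV$ attached to $V$, and hence a compactly supported cohomology class. For any finite adelic $g$, the pullback of $\ell(\Omega)$ along $y \mapsto a(y)g$ is
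$$ \varphi(a(y)g)\bigwedge_{v \mid \infty} d\log|y|_v, $$
for a vector $W_\infty$ independent of $g$. For this vector $Z \ne 0$, by Hida's computation \cite{Hid94} or by Sun's general theorem \cite{Sun17}.

Let $U_\fm$ be the product of $\{y \in \widehat{\OOO}^\times \mid y \equiv 1 \bmod \fm\}$ and the unit circles at the complex places. The map $y \mapsto a(y)u(T_\fm)$ descends to a proper map on $x / U_\fm$, which is a finite union of quotients of $\RR^t$ by lattices of rank $t - 1$. The volume of $U_\fm$ is a constant divided by $\#(\OOO / \fm)^\times$. Thus $\mu_\fm(x)$ is the integral of $\ell(\Omega)$ over $x / U_\fm$, multiplied by a constant and divided by $\#(F^\times \cap U_\fm)$. This last number divides the number of roots of unity in $F$.

Now $V$ is defined over a finite extension of $\QQ_p$, and has a lattice $V_0$ over its ring of integers that is stable under the component of $U$ at $p$. The lattices $g_pV_0$ form a subsheaf $\VVV_0 \subseteq \VVV$, and the class of $\Omega$ is a fixed $\overline{\QQ}_p$-linear combination of finitely many classes in $H_c^t(\VVV_0)$. On $x / U_\fm$, the functional $\ell$ maps $\VVV_0$ into the constant sheaf $\ell(u(T_\fm)_pV_0)$, so the integrals of these classes lie in this fractional ideal. There are only finitely many possibilities for $u(T_\fm)_p$, so the integrals are bounded.
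\end{proof}

These modular symbols interpolate the twisted L-values, including those with imprimitive characters.

\begin{lemma}
\label{lem:birch}
Let $\chi$ be a character of $\Cl_\fm$. Then
$$ \sum_{x \in \Cl_\fm} \chi(x)\mu_\fm(x) = ZL(\half, \pi \otimes \chi)\prod_{\fp \mid \fm} g_\fp(\chi). $$
If $\chi$ is ramified at $\fp$, then $g_\fp(\chi)$ is a non-zero Gauss sum that only depends on the restriction of $\chi$ to $\OOO_\fp^\times$. Otherwise $g_\fp(\chi) = P_{\pi, \fp}(\chi(\fp))$, where
$$ P_{\pi, \fp}(z) = -1 + \lambda(\fp)\sqrt{\Nm\fp}\,z - \omega(\fp)z^2. $$
\end{lemma}

\begin{proof}
The left hand side is the value at $s = 0$ of the entire function $\#(\OOO / \fm)^\times\int \varphi(a(y)u(T_\fm))\chi(y)|y|^sd^\times y$, which unfolds to an Euler product for large $\Re(s)$. The factor at $\fp \nmid \fm$ is the local L-factor $L_\fp = L_\fp(\half + s, \pi \otimes \chi)$. At a prime $\fp \mid \fm$ where $\chi$ ramifies, $L_\fp = 1$ and only the units contribute, giving the Gauss sum. At any other $\fp \mid \fm$, the factor is
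$$ -1 + (\Nm\fp - 1)(L_\fp - 1) = L_\fp \cdot (\Nm\fp - 1 - \Nm\fp\,L_\fp^{-1}), $$
and the last bracket equals $P_{\pi, \fp}(\chi(\fp))$ at $s = 0$.
\end{proof}

Now return to the setting of Section \ref{sec:simultaneous}. In the following result, implied constants may also depend on $d$, $r$, and $\chi$.

\begin{proposition}
\label{prop:propagate}
Let $\chi$ be a suitable character, and let $p^j > 1$ be a prime power dividing $d / e_2$. Then for large $X$, there are $\gg X / \log X$ characters $\xi$ of order $p^j$ with the following properties. The conductor of $\xi$ has norm at most $X$ and is coprime to that of $\chi$, some inertia group has image of order $p^j$ under $\xi$, and $\chi\xi$ is suitable.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the group of $\alpha \in F^\times$ such that $(\alpha)$ is the $p^j$-th power of a fractional ideal, which is finite modulo $p^j$-th powers. The extension $F'$ of $F$ generated by all $p^j$-th roots of elements of $\Sigma$ is unramified at the finite places not above $p$. The extension cut out by $\Psi$ is totally ramified above $r \ne p$, so the two are linearly disjoint. Hence the set $\PPP$ of primes $\fp$ that split completely in $F'$, and at which the characters in $\Psi$ take values of order $e_2$, has positive density. Remove from $\PPP$ the primes in $S$ and those dividing $pr$ or the conductor of $\chi$.

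For $\fp \in \PPP$, a character of $(\OOO / \fp)^\times$ of order $p^j$ is trivial on the elements of $\Sigma$ coprime to $\fp$. It therefore factors through the subgroup $(\OOO / \fp)^\times / \OOO^\times$ of $\Cl_\fp$, and is trivial on the $p^j$-th powers of $\Cl_\fp$ that lie in this subgroup. Thus it extends to a character $\xi_\fp$ of $\Cl_\fp$ of order $p^j$. For a finite subset $I \subseteq \PPP$, write $\xi_I = \prod_{\fp \in I} \xi_\fp$.

For $\psi \in \Psi$, let $\PPP_\psi$ be the set of $\fp \in \PPP$ such that $|P_{\pi_i, \fp}(\chi\psi(\fp))|_p \ge 1$ for all $1 \le i \le k$. These sets cover $\PPP$. Indeed, for a given $\fp$, the roots of unity $\chi\psi(\fp)$ have distinct reductions as $\psi$ varies, because $p \nmid e_2$. If $|P_{\pi_i, \fp}(z)|_p < 1$ at three of them, then Lagrange interpolation would give $|P_{\pi_i, \fp}(0)|_p < 1$, whereas $P_{\pi_i, \fp}(0) = -1$. So each $i$ excludes at most two $\psi$, and $\#\Psi > 2k$.

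Fix $\psi \in \Psi$. Call a finite subset $R \subseteq \PPP_\psi$ \textbf{null} if $\prod_{i = 1}^k L(\half, \pi_i \otimes \chi\psi\xi_I) = 0$ for every non-empty $I \subseteq R$. The main point is that null sets have bounded size. Let $\fm$ be the product of the conductor of $\chi\psi$ and the primes in a null set $R$, and let $\mu_{i, \fm}$ be the modular symbols of $\pi_i$. For a character $\xi$ of $\Cl_\fm$, set
$$ \Theta(\xi) = \prod_{i = 1}^k \sum_{x \in \Cl_\fm} (\chi\psi\xi)(x)\mu_{i, \fm}(x) = \sum_{x \in \Cl_\fm} b(x)\xi(x). $$
By Lemma \ref{lem:bounded}, $|b(x)|_p \le b_1$ for a constant $b_1$ independent of $R$. By Lemma \ref{lem:birch}, the suitability of $\chi$, and the definition of $\PPP_\psi$, there is a constant $b_2 > 0$ independent of $R$ such that $|\Theta(1)|_p \ge b_2$. The same lemma shows that $\Theta(\xi_I) = 0$ for non-empty $I \subseteq R$, so
$$ \Theta(1) = \sum_{I \subseteq R} (-1)^{\#I}\Theta(\xi_I) = \sum_{x \in \Cl_\fm} b(x)\prod_{\fp \in R} (1 - \xi_\fp(x)). $$
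Therefore $b_2 \le b_1|1 - \zeta_{p^j}|_p^{\#R}$, which bounds $\#R$.

The empty set is null, so there is a maximal null set $R_\psi \subseteq \PPP_\psi$ for each $\psi$. For any $\fp \in \PPP_\psi \setminus R_\psi$, the set $R_\psi \cup \{\fp\}$ is not null, so there is some $I \subseteq R_\psi$ such that $\chi\xi_I\xi_\fp$ satisfies \eqref{eq:nonzero}, and is hence suitable. The character $\xi = \xi_I\xi_\fp$ has inertia of order $p^j$ at $\fp$ and conductor of norm $O(\Nm\fp)$. Distinct primes of $\PPP$ outside the finite set $\bigcup_\psi R_\psi$ give distinct $\xi$, so the count follows from Chebotarev's density theorem.
\end{proof}

\begin{theorem}
\label{thm:order}
Let $\pi_1, \dots, \pi_k$ be representations of even weight, and let $S$ be a finite set of primes of $F$. Then there is a set of positive integers $d$ of natural density one with the following property. For large $X$, there are $\gg_{d, S} X / \log X$ characters $\chi$ of order $d$, unramified at $S$ and with conductor of norm at most $X$, such that $L(\half, \pi_i \otimes \chi) \ne 0$ for all $1 \le i \le k$.
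\end{theorem}

\begin{proof}
Take $y$ large and $\pi_0 = \pi_1$, and let $d \in D(y)$, which has density one by Proposition \ref{prop:density}. Start with the suitable character given by Proposition \ref{prop:suitable}, and apply Proposition \ref{prop:propagate} in turn to each prime power exactly dividing $d / e_2$. There is at least one, since $d / e_2 \ge e_1 > 1$. Keep a single character at each step but the last, and keep all of them at the last step. This gives $\gg X / \log X$ suitable characters with conductor of norm $O(X)$. Each step ramifies only at new primes, so the order of inertia at those primes is unchanged by later steps, and these characters have order exactly $d / e_2$. Multiplying them by a fixed $\psi \in \Psi$ gives characters of order $d$, for which the L-values are non-zero by \eqref{eq:nonzero}.
\end{proof}

Over $\QQ$, this has the following consequence for abelian varieties that need not be simple or of analytic rank zero.

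\begin{corollary}
Let $A$ be an abelian variety over $\QQ$ that is a quotient of $J_1(N)$ for some $N$. Then for all $d$ outside a set of density zero, there are infinitely many cyclic extensions $K / \QQ$ of degree $d$ such that the points of $A$ over the proper subfields of $K$ generate a subgroup of finite index in $A(K)$.
\end{corollary}

\begin{proof}
The L-function of $A$ is a product of L-functions of weight two newforms, so Theorem \ref{thm:order} gives infinitely many $\chi$ of order $d$ with $L(A, \chi, 1) \ne 0$. Let $K$ be the field cut out by $\chi$. Kato proved that this non-vanishing forces the $\chi$-part of $A(K)$ to be finite \cite[Corollary 14.3]{Kat04}. Since $A(K) \otimes \CC$ is a rational representation of $\mathrm{Gal}(K / \QQ)$, it then contains no faithful character, and every other character factors through a proper subfield.
\end{proof}

\end{document}
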